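\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ex}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Ad}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{D}[thm]{Definition}
\numberwithin{equation}{section}

\title[The exact Bogomolov-type bound]{The exact Bogomolov-type bound, uniformly in the semiabelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be transverse, of codimension $c$, in a translate $H$ of a semiabelian variety. Up to a constant depending only on the dimension, we determine the best lower bound for the essential minimum of $Y$ in terms of $\deg H/\deg Y$ and of the heights of the extension classes. For abelian varieties this gives the bound of Checcoli, Veneziano and Viada with no hypothesis and no loss in the exponent $1/c$. For non-split extensions that exponent is false. The correct one is $2/(2c-\min(\varrho,c-1))$, where $\varrho$ is the rank of the extension.
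\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\Qb$. Let $G$ be a semiabelian variety of dimension $n=g+r$, with abelian quotient $\pi:G\to A$ of dimension $g$ and maximal torus $T$ of dimension $r$. Let $X$ be the character group of $T$. The push-out $G_\chi$ of $G$ by $\chi\in X$ is the complement of the zero section in a rigidified line bundle $Q_\chi\in\mathrm{Pic}^0(A)$. We view $\chi$ as a nowhere vanishing section of $\pi^*Q_\chi$. For a place $v$ we put $\lambda_{\chi,v}=\log\|\chi\|_v$, using the canonical metric. This is a homomorphism $G(\C_v)\to\R$, and it is linear in $\chi$.

A \emph{polarisation} $L$ of $G$ consists of a symmetric ample $\Q$-line bundle $N$ on $A$ and a rational polytope $\Delta=-\Delta\subset X_\R$ with non-empty interior. The polytope defines an equivariant compactification $\overline G$ and a boundary divisor $M_\Delta$. Degrees $\deg_L$ are intersection numbers with the ample class $L=\pi^*N+M_\Delta$. The canonical height is
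\[
\hat h_L(x)=\hat h_N(\pi x)+\sum_v n_v\max_{\chi\in\Delta}\lambda_{\chi,v}(x),
\]
where the $n_v$ are the normalised local degrees. When $\Delta$ is the standard cube, $\overline G$ is the usual $(\mathbb P^1)^r$-bundle. The \emph{essential minimum} $\mu_L(Y)$ of $Y\subseteq G$ is the infimum of the $\theta$ such that the points of height at most $\theta$ are dense in $Y$.

By a translate we mean a translate of a connected algebraic subgroup. An irreducible $Y$ is \emph{transverse in} a translate $H$ if $H$ is the smallest translate containing it. If $Y\neq H$, then $\mu_L(Y)>0$. This is part of the Bogomolov conjecture, proved for abelian varieties by Ullmo \cite{Ull} and Zhang \cite{Zh98}, for $G$ isogenous to $A\times T$ by Chambert-Loir \cite{CL}, and in general by David and Philippon \cite{DP00} and again by K\"uhne \cite{Ku}.

For tori and abelian varieties, the conjectures of Amoroso and David \cite{AD} and of David and Philippon \cite{DP07} predict a bound of the shape
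\begin{equation}\label{expected}
\mu_L(Y)\gg\left(\frac{\deg_LH}{\deg_LY}\right)^{1/c},\qquad c=\codim_HY .
\end{equation}
For $H=G$, bounds of this shape with a logarithmic loss were proved for tori in \cite{AD,AV}, and by Galateau \cite{Gal} for abelian varieties with a positive density of ordinary primes. Under the same hypothesis, Checcoli, Veneziano and Viada \cite{CVV} treated every $H$. They showed that, for $\eta>0$,
\begin{equation}\label{cvv}
\mu_L(Y)\ge c(A,L,\eta)\,\frac{(\deg_LH)^{1/c-\eta}}{(\deg_LY)^{1/c+\eta}} .
\end{equation}
For semiabelian varieties, uniform statements in which the dependence on the degree is not specified are due to Hultberg \cite{Hul} and to Han, Luo and Yu \cite{HLY}.

We find the exact form that \eqref{expected} takes for all $G$, all $L$ and all $H$. It involves the following invariants. Let $\langle\, ,\rangle$ be the scalar product on $A(\Qb)\otimes\R$ with $\langle a,a\rangle=\hat h_N(a)$. Define $b_\chi$ by $\hat h_{Q_\chi}=2\langle\,\cdot\,,b_\chi\rangle$, and put $q(\chi)=\hat h_N(b_\chi)$.

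\begin{D}
The \emph{rank} $\varrho$ of $G$ is the rank of the map $\chi\mapsto b_\chi$. For $i\ge1$, the $i$-th \emph{extension height} of $(G,L)$ is
\[
q_i=\inf_F\ \max_{\chi\in\Delta}\ \dist(b_\chi,F)^2,
\]
where $F$ runs over the subspaces of $A(\Qb)\otimes\R$ of dimension less than $i$.
\end{D}

Thus $\max_\Delta q=q_1\ge q_2\ge\cdots$, and $q_i=0$ exactly for $i>\varrho$. The rank is zero exactly when $G$ is isogenous to $A\times T$.

\begin{thm}\label{main}
Let $(G,L)$ be a polarised semiabelian variety. Let $Y$ be transverse in a translate $H\subseteq G$, with $c=\codim_HY\geq1$, and write $\mu=\mu_L(Y)$. Then
\begin{equation}\label{mainineq}
\mu\prod_{i=1}^{c-1}\sqrt{\mu(\mu+q_i)}\ \ge\ \kappa\,\frac{\deg_LH}{\deg_LY},
\end{equation}
where $\kappa>0$ is effective and depends only on $\dim H$.
\end{thm}

Separating the cases $\mu\geq q_1$ and $\mu<q_1$, we obtain:

\begin{thm}\label{exponent}
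In the same situation, put $s=\min(\varrho,c-1)$ and $\mathcal R=\deg_LH/\deg_LY$. If $s=0$, then $\mu_L(Y)\ge(\kappa\mathcal R)^{1/c}$. If $s>0$, then
\[
\mu_L(Y)\ge\min\left\{(\kappa\mathcal R)^{1/c},\ \bigl(\kappa\, q_1^{-s/2}\,\mathcal R\bigr)^{2/(2c-s)}\right\}.
\]
\end{thm}

The case $s=0$ covers abelian varieties. It gives \eqref{cvv} with $\eta=0$, with no assumption on ordinary primes, and with a constant independent of $A$ and $L$. It also covers hypersurfaces of arbitrary semiabelian varieties. When $s>0$ the exponent is larger than $1/c$, and this cannot be avoided.

\begin{thm}\label{optimal}
Let $c\ge1$, $\varrho\ge0$ and $s=\min(\varrho,c-1)$. With implied constants depending only on $c$ and $\varrho$, the following hold.
\begin{enumerate}
\item[(i)] There are a fixed $(G,L)$ of rank $\varrho$ and transverse subvarieties $Y_k\subset G$ of codimension $c$, for $k\geq 1$, with
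\[
\mu_L(Y_k)\ll k^{-2},\qquad \deg_LY_k\ll k^{2c-s}.
\]
\item[(ii)] Let $\theta$ and $\theta_1\ge\dots\ge\theta_\varrho$ be any positive reals. There are $(G,L)$ of rank $\varrho$ and dimension at most $2c+\varrho+1$, and a transverse $Y\subset G$ of codimension $c$, such that $\mu_L(Y)\asymp\theta$, $q_i\asymp\theta_i$, and the two sides of \eqref{mainineq} are comparable.
\end{enumerate}
\end{thm}

So \eqref{expected} already fails for curves in a fixed semiabelian threefold, where $1/2$ has to be replaced by $2/3$. Over all $G$, the optimal exponent in codimension $c$ is $2/(c+1)$. We do not claim that every individual $G$ of rank $\varrho$ is extremal. Nor do we optimise $\kappa$, or study growth with the Faltings height of $A$.

\medskip

The central step of the proof shows that a transverse curve of small height is close to most points of the maximal compact subgroup $G^c$ of $G(\C)$. By the Hodge index theorem, the increments of Brownian motion on such a curve are almost independent of the starting point. They are nearly Gaussian in the abelian directions and nearly Cauchy in the toric ones. Hence the stationary measure is almost invariant under $G^c$.

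Several ingredients come from earlier work. Comparing two polarisations on a power of the variety is the idea of Ullmo and Zhang; see Yap \cite{Yap} for a quantitative use of equidistribution in this problem. Bounding energies by heights is familiar from Favre and Rivera-Letelier \cite{FRL}. For curves in their Jacobians, the forms $\beta_{jk}$ below are those in Zhang's $\varphi$-invariant, which de Jong and Wilms compared with heights (see \cite{dJ,Wil}). Shrinking $\Delta$ to make the extension heights small is K\"uhne's device \cite{Ku}; see also \cite{BS}. We also use the variance bound of Kipnis and Varadhan \cite{KV}, and the Cauchy law arises as in Spitzer \cite{Sp}.

Section \ref{prel} collects preliminaries and reduces the problem to curves. Section \ref{hodge} contains the estimates from the Hodge index theorem, and Section \ref{equi} the equidistribution. In Section \ref{proof} we prove Theorem \ref{main}, first for $H=G$ and then for translates. Theorem \ref{optimal} is proved in Section \ref{examples}.

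\section{Preliminaries}\label{prel}

Until the end of Section \ref{proof}, implied constants are effective and depend only on $n=\dim G$. We omit $\pi^*$ from the notation.

\subsection{Basic relations of degrees}
The nef divisor $M_\Delta$ is defined for every symmetric rational polytope. Intersections are computed on any toric bundle on which all the divisors involved are defined. The map $\Delta\mapsto M_\Delta$ is additive, and $M_{\Delta'}-M_\Delta$ is an effective boundary divisor if $\Delta\subseteq\Delta'$. So degrees increase with $\Delta$. They are invariant under translation.

For $\chi\in X_\Q$ write $M_\chi=M_{[-\chi,\chi]}=M^+_\chi+M^-_\chi$, where $M_\chi^+$ and $M^-_\chi$ are the poles and the zeros of the section $\chi$. These are disjoint and $M^-_\chi-M^+_\chi\sim Q_\chi$. Hence $M_\chi^2$ is numerically trivial.

\begin{lem}\label{basis}
Let $\|\cdot\|$ be a seminorm on $X_\R$ with rational kernel. There is a basis $(\chi_j)$ of $X_\Q$ such that the box $\square=\sum_j[-\chi_j,\chi_j]$ satisfies $\square\subseteq\Delta\subseteq O(1)\square$, and such that $\|\sum t_j\chi_j\|\asymp\sum|t_j|\,\|\chi_j\|$.
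\end{lem}

\begin{proof}
By John's theorem, the gauge of $\Delta$ and $\|\cdot\|$ are comparable to square roots of quadratic forms. Diagonalise the two forms simultaneously and rescale. Then move the basis slightly to make it rational, keeping the vectors of the kernel in the kernel.
\end{proof}

\subsection{Basic relations of heights}
We use the adelic line bundles of \cite{Zh95}, allowing real coefficients by continuity. Intersection numbers are divided by the degree of a field of definition $K$, which we take totally imaginary. We write $\Av$ for the average over its archimedean places $\sigma$. The bundle $\bar D+t$ is $\bar D$ with its archimedean metrics rescaled so that heights increase by $t$. A family $u=(u_\sigma)$ of smooth functions is a metrised trivial bundle with curvature $dd^cu_\sigma$, where $dd^c\log|z|=\delta_0$.

We call $\bar D$ \emph{nef} if it is semipositive and all points have non-negative height. Intersection numbers of nef bundles on effective cycles are non-negative. We need four standard facts, for $Z$ irreducible and projective of dimension $k$.

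\smallskip
(A) For a rational section $\mathbf s$ of $D_0$,
\[
\bar D_0\cdots\bar D_k\, Z=\bar D_1\cdots\bar D_k\,\mathrm{div}(\mathbf s)-\sum_vn_v\int\log\|\mathbf s\|_v\,c_1(\bar D_1)\cdots c_1(\bar D_k).
\]

(B) If $D$ is ample and $\bar D$ is semipositive, then $\bar D^{k+1}Z$ is at most $(k+1)D^kZ$ times the essential minimum of $Z$ \cite[Theorem 1.10]{Zh95}.

(C) If $D$ is ample, $\bar D$ is nef and $t>0$, then the sections of large multiples of $\bar D+t$ are spanned by sections of norm at most $1$ at every place \cite[Theorem 1.8]{Zh95}.

(D) \emph{Hodge index theorem} \cite[Theorem 1.3]{YZ}. Let $Z$ be smooth, $F$ ample and $\bar F$ nef. Then the form $-\bar D^2\bar F^{k-1}$ is non-negative on the integrable $\bar D$ with $DF^{k-1}=0$. In particular it satisfies the Cauchy--Schwarz inequality there.

\smallskip
We give $N$ and $Q_\chi$ their canonical metrics. The curvature of $\bar Q_\chi$ vanishes at every place. We give $M_\Delta$ and $M^\pm_\chi$ the Green functions $\max_\Delta\lambda_{\chi,v}$ and $\max(0,\pm\lambda_{\chi,v})$. The next lemma is essentially in \cite{CL}.

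\begin{lem}\label{nef}
For every symmetric rational polytope $\Delta$, the bundles $\bar M_\Delta$ and $\bar M^\pm_\chi$ are semipositive, and $\bar N+\bar M_\Delta+\max_\Delta q$ is nef.
\end{lem}

\begin{proof}
We may assume $\Delta$ integral. Each vertex $\chi$ is a global section of $\bar M_\Delta+\bar Q_\chi$, and at every point the largest of their norms is $1$. As the $\bar Q_\chi$ are flat, $\bar M_\Delta$ is semipositive. The same argument applies to $\bar M^\pm_\chi$. At any $x\in\overline G$ one of these sections does not vanish. So the height of $x$ for $\bar N+\bar M_\Delta$ is at least $\hat h_N(\pi x)-2\langle\pi x,b_\chi\rangle\ge-q(\chi)$.
\end{proof}

\subsection{Small curves}

\begin{propo}\label{curve}
Let $Y\neq G$ be transverse in $G$, and let $\eps>0$ satisfy $\mu_L(Y)+q_1\le\eps$. There are a smooth projective curve $C$, a non-constant map $C\to\overline Y$ whose image meets $G$, and a nef bundle $\bar\xi$ of degree $1$ on $C$ with smooth strictly positive archimedean curvature, such that:
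\begin{enumerate}
\item[(i)] $\pi(C)$ is transverse in $A$, and $d_\chi=\sum_{p\in C}|\ord_p\chi|$ is a norm on $X_\R$;
\item[(ii)] $\bar\xi\bar L\ll\eps$ and $\bar\xi^2\ll\eps/\deg_LC$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\widetilde Y$ be the normalisation of $\overline Y$, let $d=\dim Y$, and put $\bar L'=\bar L+2\eps$. Let $C$ be the normalisation of the curve cut on $\widetilde Y$ by $d-1$ general sections of a large multiple $kL$. It is irreducible by Bertini's theorem.

Apply (C) to $\bar L+\frac32\eps$. We get a basis of sections of $k\bar L'$ with norms at most $1$, and at most $e^{-k\eps/2}$ at the archimedean places. For $k$ large, their combinations with roots of unity as coefficients still have norms at most $1$. These combinations are Zariski dense, so we may take our sections among them. By (A) and (B),
\[
\frac{\bar L'^2C}{\deg_LC}\le\frac{\bar L'^{d+1}\widetilde Y}{\deg_LY}\ll\eps .
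\]
Take for $\bar\xi$ the bundle $\bar L'/\deg_LC$, after regularising its archimedean metrics and adding a tiny constant. This gives (ii).

Let $N'$ be ample on a non-zero quotient of $A$. Then $N'L^{d-1}\widetilde Y>0$ by transversality, so $N'C>0$. Hence $\pi(C)$ is transverse.

Suppose that a non-zero $\chi\in X$ had no zeros or poles on $\widetilde Y$. Then $Y\to G_\chi$ would extend to the complete variety $\widetilde Y$. Its image would lie in a translate of a complete subgroup of $G_\chi$, against transversality. So the orders along the boundary divisors of $\widetilde Y$ span the dual of $X_\R$. A general $C$ meets each of these divisors at a smooth point lying on no other one. This proves (i).
\end{proof}

\section{Estimates on a small curve}\label{hodge}

In this section and the next we fix $C$, $\bar\xi$ and $\eps\le1$ as in Proposition \ref{curve}. We write $m=m_\sigma$ for the curvature of $\bar\xi$. It is a probability measure on $C_\sigma(\C)$.

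\subsection{Definitions}
Let $\Sigma\in\mathrm{End}(A)_\Q$ be the endomorphism attached to $C$ and $N$ (see \cite[\S\S5.4, 11.6]{BL}). It sends $b$ to the sum in $A$ of a divisor of $(N-t_b^*N)|_C$. By this definition and (A),
\begin{equation}\label{sigma}
\sum_p\ord_p(\chi)\,\pi(p)=-\Sigma b_\chi,\qquad \bar Q_\chi^2=-2\langle b_\chi,\Sigma b_\chi\rangle\quad\text{on }C.
\end{equation}
Choose linear coordinates $z_1,\dots,z_g$ on $\mathrm{Lie}\,A_\sigma$ with $c_1(\bar N)=\sum_j\beta_{jj}$, where $\beta_{jk}=\frac i2dz_j\wedge d\bar z_k$. The matrix of $\Sigma$ is $(\int_C\beta_{jk})$. It is positive definite because $\pi(C)$ is transverse. We choose the coordinates so that it is diagonal, with entries $w_1,\dots,w_g$ independent of $\sigma$.

If $e\in\mathrm{End}(A)_\R$ is symmetric and non-negative, we write $\bar N_e$ for the nef symmetric class with height $\langle a,ea\rangle$. Its degree on $C$ is the trace of $e\Sigma$ on $\mathrm{Lie}\,A$.

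Let $\chi_{g+1},\dots,\chi_n$ be the basis given by Lemma \ref{basis} for the norm $d_\chi$, and put $w_j=d_{\chi_j}$ for $j>g$. Then $0<w_j\le\deg_LC$ for all $j\le n$. Let $z_\chi$ be the complex linear form on $\mathrm{Lie}\,G_\sigma$ with real part $\lambda_\chi=\lambda_{\chi,\sigma}$. For $j>g$ put $z_j=z_{\chi_j}$ and $\lambda_j=\lambda_{\chi_j}$.

The $w_j$ can have very different sizes, so we work at one scale $\tau>0$ at a time. Call $j$ \emph{fast} if $\tau w_j\ge\sqrt\eps$, and \emph{slow} otherwise. Put
\[
a_j=\begin{cases}(\tau w_j)^{1/2}&j\le g,\\ \tau w_j&j>g,\end{cases}
\qquad\qquad \eps_\tau=\max_{j\text{ fast}}\frac{\eps}{\tau w_j}\le1 .
\]
Write $\En(f)=\int df\wedge d^cf$. For a smooth $2$-form $\alpha$ on $C_\sigma(\C)$, put $\alpha^\circ=\alpha-(\int\alpha)m$ and
\[
\|\alpha\|_\tau=\tau\sup\left\{\Bigl|\int f\alpha^\circ\Bigr|\ :\ f\text{ real and smooth},\ |f|\le1,\ \En(f)\le1/\tau\right\}.
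\]
For $\bar D$ of degree $d$ on $C$, put $[\bar D]^2=-(\bar D-d\bar\xi)^2$. By (D) this defines a seminorm, and
\begin{equation}\label{energy}
[\bar D]^2\le2d\,\bar\xi\bar D-\bar D^2,\qquad \Av\|c_1(\bar D)\|_\tau\le\sqrt\tau\,[\bar D].
\end{equation}
The second inequality, for smooth metrics, is Cauchy--Schwarz for $\bar D-d\bar\xi$ and a family $(f_\sigma)$.

\subsection{The abelian directions}

\begin{propo}\label{abelian}
If $j,k\le g$ are fast, then $\Av\|\beta_{jk}\|_\tau\ll a_ja_k\,\eps_\tau^{1/4}$.
\end{propo}

\begin{proof}
Let $e$ act as $1/w_j$ on the fast eigenspaces of $\Sigma$ and as $0$ on the others. The nef bundle $\bar F=\bar N_e+\bar\xi$ has degree $\asymp1$, and $\bar\xi\bar F\ll\tau\eps_\tau$ by Proposition \ref{curve}. By \eqref{energy}, $\bar F^2\ll\tau\eps_\tau$.

On $C\times C$ we use the indices $1,2$ for the two projections. Consider the nef and ample bundles
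\[
\bar F_0=\bar\xi_1+\bar\xi_2,\qquad \bar F_\pm=\bar F_0+(\pi_1\pm\pi_2)^*\bar N_e .
\]
Subtracting any of them from $2(\bar F_1+\bar F_2)$ leaves a nef bundle. Moreover $(\bar F_1+\bar F_2)^3=6\deg F\cdot\bar F^2$. So their geometric intersection numbers are $\asymp1$, and their arithmetic ones are $\ll\tau\eps_\tau$.

Let $f=(f_\sigma)$ be real with $|f|\le2$, $\int fm=0$ and $\En(f)\le1/\tau$. Put $u(x,y)=f(x)f(y)$. Let $\bar D,\bar D',\bar D''$ be among $\bar F_0,\bar F_\pm$, and choose $t\asymp1$ with $(D'-tD'')D=0$. We have
\[
-u^2\bar D=\Av\int du\wedge d^cu\wedge c_1(\bar D)\ll\frac1\tau,
\]
\[
-(\bar D'-t\bar D'')^2\bar D\le2t\,\bar D'\bar D''\bar D\ll\tau\eps_\tau .
\]
By (D), $u\bar D'\bar D=t\,u\bar D''\bar D+O(\sqrt{\eps_\tau})$. We use this twice and note that $u\bar F_0^2=0$. This gives $|u\bar D\bar D'|\ll\sqrt{\eps_\tau}$ for every pair. Hence $|u\bar P^2|\ll\sqrt{\eps_\tau}$, where $2\bar P=\bar F_+-\bar F_-$.

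With sums over the fast indices $j,k\le g$, we have
\begin{align*}
c_1(\bar P)&=\sum_j\frac{i}{2w_j}\bigl(dz_j(x)\wedge d\bar z_j(y)+dz_j(y)\wedge d\bar z_j(x)\bigr),\\
c_1(\bar P)^2&=-2\sum_{j,k}\frac{\beta_{jk}(x)\wedge\overline{\beta_{jk}(y)}}{w_jw_k}.
\end{align*}
Therefore $\Av\sum_{j,k}|\int f\beta_{jk}|^2/(w_jw_k)\ll\sqrt{\eps_\tau}$. The $f_\sigma$ can be chosen independently of each other, so the claim follows.
\end{proof}

\subsection{The toric directions}

\begin{propo}\label{toric}
Let $\chi=\sum t_j\chi_j/a_j$ be rational, where the sum is over the fast $j>g$ and $|t_j|\le1$. Then
\[
\tau d_\chi\ll1,\qquad\Av\int|\lambda_\chi|\,m\ll\eps_\tau,\qquad\tau[\bar M_\chi]^2\ll\eps_\tau .
\]
\end{propo}

\begin{proof}
The first bound is clear. We have $\chi\in(\eps_\tau/\eps)\Delta$. By homogeneity it is enough to show that, for rational $\chi\neq 0$ in $\Delta$,
\begin{equation}\label{unit}
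\Av\int|\lambda_\chi|\,m\ll\eps,\qquad[\bar M_\chi]^2\ll\eps\,d_\chi .
\end{equation}
Write $\bar M$, $b$, $d$ for $\bar M_\chi$, $b_\chi$, $d_\chi$. By (A), $\Av\int|\lambda_\chi|m\le\bar\xi\bar M\le\bar\xi\bar L\ll\eps$. Also by (A), $\bar M^+\bar M^-\ge0$, so that $\bar M^2\ge\bar Q_\chi^2$. Then \eqref{sigma} and \eqref{energy} give
\[
[\bar M]^2\ll\eps d+\langle b,\Sigma b\rangle .
\]

Put $e=d(d+\Sigma)^{-1}$. Then $e\le1$, $e\Sigma\le d$ and $\Sigma=e\Sigma+e\Sigma^2/d$. We use \eqref{sigma}, the convexity of $\hat h_{N_e}$, and (A):
\[
\langle b,\Sigma b\rangle\le d\,q(\chi)+\frac1d\hat h_{N_e}(\Sigma b)
\le\eps d+\sum_p|\ord_p\chi|\,\hat h_{N_e}(\pi p)\le\eps d+\bar N_e\bar M .
\]
Now $\deg N_e\le gd$ and $\bar\xi\bar N_e\ll\eps$, so $[\bar N_e]^2\ll\eps d$. By Cauchy--Schwarz,
\[
\bar N_e\bar M\le[\bar N_e][\bar M]+gd\,\bar\xi\bar M+d\,\bar\xi\bar N_e\ll\sqrt{\eps d}\,[\bar M]+\eps d .
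\]
Thus $[\bar M]^2\ll\eps d+\sqrt{\eps d}\,[\bar M]$, which proves \eqref{unit}.
\end{proof}

\section{Equidistribution of a small curve}\label{equi}

We give $G_\sigma(\C)$ the flat metric $\sum_{j\le n}|dz_j|^2$. Its maximal compact subgroup $G^c$ is the real torus defined by $\lambda_{g+1}=\dots=\lambda_n=0$. Let $V$ be the Lie algebra of $G^c$. Its coordinates are $z_j$ for $j\leq g$ and $\mathrm{Im}\,z_j$ for $j>g$. We have $G_\sigma(\C)=G^c\times\R^r$, and we write $\pr$ for the first projection.

\begin{thm}\label{equidist}
There is an effective $\gamma=\gamma(n)>0$ such that, for all $1$-Lipschitz functions $f=f_\sigma:G^c\to[0,1]$,
\[
\Av\left|\int_C(f\circ\pr)\,m-\int_{G^c}f\right|\ll\eps^\gamma .
\]
Here $G^c$ carries its Haar probability measure.
\end{thm}

\subsection{Brownian motion}
Let $W_t$ be the Brownian motion on $C_\sigma(\C)$ with generator $f\mapsto dd^cf/m$ and initial law $m$. It is stationary. Almost surely it avoids the finitely many points that map outside $G$. For a $2$-form $\alpha$ put $\Ad_t(\alpha)=\int_0^t(\alpha/m)(W_s)\,ds$, so that $\Ex\Ad_t(\alpha)=t\int\alpha$. If $h$ is a multivalued real harmonic function with single-valued differential, then $h(W_t)-h(W_0)$ is a local martingale with quadratic variation $2\Ad_t(dh\wedge d^ch)$.

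\begin{lem}\label{lln}
For $\alpha$ real and smooth, $\Ex\,|\Ad_\tau(\alpha)-\tau\int\alpha|\le2\|\alpha\|_\tau$.
\end{lem}

\begin{proof}
Let $\varsigma$ be the sign of $\Ad_\tau(\alpha^\circ)$. The functional $\omega\mapsto\tau^{-1}\Ex(\varsigma\Ad_\tau(\omega))$ is bounded by $\int|\omega|$. So it equals $\int f\omega$ for some $f$ with $|f|\le1$.

Let $u$ be smooth. Expanding $u$ in eigenfunctions of the generator gives $\Ex\Ad_\tau(dd^cu)^2\le2\tau\En(u)$. Hence $|\int f\,dd^cu|^2\le2\En(u)/\tau$, which means that $\En(f)\le2/\tau$. Smoothing $f$ by the heat semigroup preserves both bounds on $f$. Therefore $\Ex|\Ad_\tau(\alpha^\circ)|=\tau\int f\alpha^\circ\le2\|\alpha\|_\tau$.
\end{proof}

Let $S\in V$ be the increment on $[0,\tau]$ of a continuous lift of $\pr(W_t)$. Every real linear form on $V$ can be written $\ell=h+\mathrm{Im}\,z_\chi$, with $h=\mathrm{Re}\sum_{j\le g}\zeta_jz_j$ and $\chi\in X_\R$. Put
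\[
\Psi(\ell)=\int_Cdh\wedge d^ch+d_\chi=\frac1{2\pi}\sum_{j\le g}w_j|\zeta_j|^2+\sum_p|\ord_p\chi| .
\]

\begin{propo}\label{charfn}
Let $R\geq 1$. Suppose that $\ell$ involves only fast coordinates, and that its $j$-th coefficient has modulus at most $R/a_j$. Then
\[
\Av\,\Ex\,\bigl|\Ex(e^{i\ell(S)}\mid W_0)-e^{-\tau\Psi(\ell)}\bigr|\ll R^2\eps_\tau^{1/12}.
\]
\end{propo}

\begin{proof}
By continuity we may assume that $\chi$ is rational. Put $\lambda=\lambda_\chi$, $\omega=dh\wedge d^ch$ and $\omega'=d\lambda\wedge d^c\lambda$. The flux of $d^c\lambda$ through a level set of $\lambda$ is $d_\chi/2$. So for $F\ge0$,
\begin{equation}\label{coarea}
\int_CF(\lambda)\,\omega'=\frac{d_\chi}2\int_\R F .
\end{equation}
Let $\varphi$ be smooth, even and convex, with $\varphi(x)=|x|$ for $|x|\ge\eta$. We shall let $\eta\to0$. The form $\varphi''(\lambda)\omega'$ is smooth on $C_\sigma(\C)$. It is the curvature of the metric on $M_\chi$ with Green function $\varphi(\lambda)$, which tends uniformly to the canonical one. So $\alpha=\omega+\varphi''(\lambda)\omega'$ is smooth and non-negative, with mass $\Psi=\Psi(\ell)$.

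Consider the multivalued function $U=e^{i\ell-\varphi(\lambda)}$. Since $h$ is harmonic and $\mathrm{Im}\,z_\chi$ is conjugate to $\lambda$, a direct computation gives
\[
dd^cU=U(\alpha'-\alpha),\qquad|\alpha'|\le(1-\varphi'(\lambda)^2)\,\omega'+4\sqrt{\omega\omega'} .
\]
Let $U_t$ be its value along $W_t$, on the branch where $\ell$ vanishes at time $0$. Let $t_0$ be the first time at which $\Ad_t(\alpha)=\tau\Psi+1$, or $\tau$ if this is smaller. Up to time $t_0$ the process $U_t\exp(\Ad_t(\alpha)-\tau\Psi)$ is bounded by $e^{1-|\lambda|}$. By It\^o's formula, its drift is the process itself times $\alpha'/m$. Optional stopping gives
\[
\Ex\,\Bigl|\Ex\bigl(U_{t_0}e^{\Ad_{t_0}(\alpha)-\tau\Psi}\mid W_0\bigr)-U_0e^{-\tau\Psi}\Bigr|\ll\tau\int e^{-|\lambda|}|\alpha'| .
\]
We have $|U_0-1|\le\varphi(\lambda(W_0))$. Treating the cases $t_0=\tau$ and $t_0<\tau$ separately, we also have
\[
\bigl|U_{t_0}e^{\Ad_{t_0}(\alpha)-\tau\Psi}-e^{i\ell(S)}\bigr|\ll|\Ad_\tau(\alpha)-\tau\Psi|+\varphi(\lambda(W_\tau)).
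\]
By Lemma \ref{lln}, the quantity to be estimated is
\[
\ll\Av\Bigl(\|\alpha\|_\tau+\int\varphi(\lambda)\,m+\tau\int e^{-|\lambda|}|\alpha'|\Bigr).
\]
Let $\eta\to0$. The first two terms contribute $\ll R^2\eps_\tau^{1/4}$, by \eqref{energy} and Propositions \ref{abelian} and \ref{toric}. The contribution of $(1-\varphi'^2)\omega'$ tends to $0$ by \eqref{coarea}.

It remains to bound $\tau\int e^{-|\lambda|}\sqrt{\omega\omega'}$. This is at most $R^2$ times the same expression for $\ell/R$, so we may take $R=1$. Let $\delta>0$. We have
\[
\tau\int\omega\ll1,\qquad\tau\int e^{-2|\lambda|}\omega'\ll1,\qquad\tau\int_{|\lambda|\le\delta}\omega'\ll\delta .
\]
The Lipschitz function $F=\min(1,|\lambda|/\delta)$ has $\En(F)\ll1/(\tau\delta)$. So for $\delta\le1$,
\[
\tau\int_{|\lambda|\ge\delta}\omega\le\tau\int F\omega\ll\delta^{-1/2}\|\omega\|_\tau+\delta^{-1}\int|\lambda|\,m .
\]
For $\delta=\eps_\tau^{1/6}$ the average of the right side is $\ll\delta$. Cauchy--Schwarz on the two regions $|\lambda|\le\delta$ and $|\lambda|\ge\delta$ gives $\Av\,\tau\int e^{-|\lambda|}\sqrt{\omega\omega'}\ll\sqrt\delta$.
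\end{proof}

\subsection{The limiting law}
Let $P_\tau$ be the probability measure on $V$ with Fourier transform $e^{-\tau\Psi}$. It is a convolution of a Gaussian law and of Cauchy laws along lines, and $P_\tau*P_\tau=P_{2\tau}$. The \emph{scaled coordinates} $y$ on $V$ are obtained by dividing the $j$-th coordinate by $a_j$.

\begin{lem}\label{law}
In the scaled coordinates, $P_\tau(|y|>R)\ll1/R$, and $P_\tau$ has a density whose gradient has $L^1$-norm $\ll1$.
\end{lem}

\begin{proof}
Each coordinate is Gaussian or Cauchy with a fixed parameter, which gives the first claim. The second is clear for the Gaussian factor. The toric factor has Fourier transform $e^{-\Psi_0}$, where $\Psi_0(t)=\sum_p c_p|e_p\cdot t|\asymp|t|$ by the choice of the $\chi_j$. Here the $e_p$ are unit vectors, $c_p>0$ and $\sum c_p\ll1$.

In each term write $|x|=\int_\R(1-\cos sx)\,ds/\pi s^2$, and keep only the range $|s|\le1$. We obtain a function $\Psi_1\ge\Psi_0-O(1)$, whose derivatives of each order are $O(1+|t|)$. So $e^{-\Psi_1}$ has bounded Schwartz seminorms. It is the Fourier transform of a convolution factor of our law, and the claim follows.
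\end{proof}

\begin{proof}[Proof of Theorem \ref{equidist}]
Put $f_\tau=f*P_\tau$. It is $1$-Lipschitz. By Lemma \ref{law} it is also $O(1)$-Lipschitz in the scaled coordinates. It tends uniformly to $f$ as $\tau\to0$, and to $\int_{G^c}f$ as $\tau\to\infty$. So the difference to be estimated is $\sum_{\tau\in2^{\mathbb Z}}D_\tau$, where by stationarity
\[
D_\tau=\int_C(f_\tau-f_{2\tau})\circ\pr\ m=\Ex\bigl(f_\tau(x_0+S)-f_\tau(x_0+S')\bigr).
\]
Here $x_0=\pr(W_0)$, and $S'$ has law $P_\tau$ and is independent of $W$.

We first show that for slow $j$,
\begin{equation}\label{slow}
\Av\,\Ex\min(1,|S_j|)\ll(\tau w_j)^{1/3}.
\end{equation}
For $j\le g$ this follows from $\Ex|S_j|^2\ll\tau w_j$. Let $j>g$ and $R\ge1$. By \eqref{unit}, the average probability that $|\lambda_j(W_0)|>R$ is $\ll1/R$. On the complementary event, stop the motion when $|\lambda_j|$ reaches $R+1$. By \eqref{coarea}, the stopped martingales $\lambda_j$ and $\mathrm{Im}\,z_j$ have expected quadratic variation $\ll R\tau w_j$ at time $\tau$. In particular the probability of stopping before $\tau$ is $\ll R\tau w_j$. So the left side of \eqref{slow} is $\ll1/R+(R\tau w_j)^{1/2}$. Take $R=(\tau w_j)^{-1/3}$.

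The bound \eqref{slow} is immediate for $S'$. So we may replace the slow coordinates of $S$ and $S'$ by $0$, at a cost of $\sum_{j\text{ slow}}(\tau w_j)^{1/3}$.

For the fast coordinates we use a smoothing inequality. Let $\nu,P$ be probability measures on $\R^k$, $k\le2n$, with $P(|y|>R)\ll1/R$. Let $F$ be bounded by $1$ and $O(1)$-Lipschitz. Then for $R\geq1$,
\[
\Bigl|\int F\,d(\nu-P)\Bigr|\ll\frac1R+R^k\int_{|t|\le R}|\hat\nu(t)-\hat P(t)|\,dt .
\]
Indeed, let $\psi$ be a $1$-Lipschitz cut-off, equal to $1$ on $|y|\le R$ and supported in $|y|\le2R$. For $F\psi$ and for $\psi$, the inequality follows by convolving with an approximate identity whose Fourier transform is supported in $|t|\le R$. The remaining part is at most $2\int(1-\psi)\,dP+|\int\psi\,d(\nu-P)|$.

We apply this in the fast scaled coordinates, with $F=f_\tau(x_0+\cdot)$ and with $\nu$ the conditional law of $S$ given $W_0$. By Proposition \ref{charfn}, the average error is $\ll R^{-1}+R^{4n+2}\eps_\tau^{1/12}$. Take $R=\eps_\tau^{-2\gamma}$ with $\gamma=1/(24(4n+3))$. We get
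\[
\Av|D_\tau|\ll\sum_{j\text{ slow}}(\tau w_j)^{1/3}+\sum_{j\text{ fast}}\Bigl(\frac\eps{\tau w_j}\Bigr)^{2\gamma}.
\]
For each $j$, the sum over $\tau\in2^{\mathbb Z}$ consists of two geometric series that meet at $\tau w_j=\sqrt\eps$. Their total is $\ll\eps^{1/6}+\eps^\gamma$.
\end{proof}

\section{The proof of the main theorem}\label{proof}

We begin with a weaker bound. It is already sharp when the extension heights are smaller than the essential minimum.

\begin{thm}\label{weak}
Let $Y$ be transverse in $G$, of codimension $c\geq 1$. Then
\[
(\mu_L(Y)+q_1)^c\,\deg_LY\gg\deg_LG .
\]
\end{thm}

\begin{proof}
Multiplying $L$ by a positive rational $t$ multiplies $\mu_L(Y)$ and $q_1$ by $t$, and $\deg_LG/\deg_LY$ by $t^c$. So it is enough to show that $\deg_LY\gg\deg_LG$ whenever $\mu_L(Y)+q_1\le\eps$, for a small $\eps$ depending only on $n$.

Take $C$ from Proposition \ref{curve}, and apply Theorem \ref{equidist} to the function $f=\min(1,\dist(\cdot,Y_\sigma))$. On $C$ we have $f\circ\pr\le\sum_j|\lambda_j|$. By \eqref{unit}, $\Av\int_{G^c}f\ll\eps^\gamma$. If $\eps$ is small, there is therefore a place $\sigma$ at which half of $G^c$ lies at distance less than $1$ from $Y_\sigma$.

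Let $x\in V$ lift such a point. By Lelong's inequality, the preimage of $Y_\sigma$ in $\mathrm{Lie}\,G_\sigma$ has volume $\gg1$ in the ball of centre $x$ and radius $2$. Integrating over a fundamental domain for $G^c$, we get
\[
\vol(G^c)\ll\vol\bigl(Y_\sigma\cap\{\max_j|\lambda_j|\le2\}\bigr).
\]
Now consider the form
\[
\Omega=c_1(\bar N)+\sum_{j>g}dd^c\log\cosh\lambda_j=\sum_{j\le g}\beta_{jj}+\sum_{j>g}\frac{\beta_{jj}}{2\pi\cosh^2\lambda_j}.
\]
It is the curvature of a continuous semipositive metric on $N+\sum M_{\chi_j}$. So $\int_Z\Omega^{\dim Z}\asymp\deg_LZ$ for every irreducible $Z\subseteq G$. For $Z=G$ this gives $\vol(G^c)\asymp\deg_LG$. For $Z=Y$ it shows that the volume on the right is $\ll\deg_LY$.
\end{proof}

We now adapt the polarisation to $Y$. Let $Y$ be transverse in $G$, of dimension $d$ and codimension $c\ge1$. Fix $\theta>\mu_L(Y)$. Apply Lemma \ref{basis} to the seminorm $\sqrt q$. Its kernel is rational, being spanned by the $\chi$ with $Q_\chi$ torsion. We get a new basis $\chi_1,\dots,\chi_r$, which we order so that $q(\chi_i)$ is non-increasing. If $q(\chi_i)>0$, the set $\{b_\chi:\chi\in\Delta\}$ contains an $i$-dimensional ball about $0$ of radius $\gg q(\chi_i)^{1/2}$. Hence
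\begin{equation}\label{widths}
q(\chi_i)\ll q_i .
\end{equation}

Call $i$ \emph{large} if $q(\chi_i)>\theta$. For large $i$, choose a rational $\delta_i>0$ with $\theta/2\le\delta_i^2q(\chi_i)\le\theta$. For the other $i$, put $\delta_i=1$. Set $\psi_i=\delta_i\chi_i$ and $M_i=M_{\psi_i}$, and let $L'=N+\sum M_i$. Then $\mu_{L'}(Y)\le\theta$, and the first extension height of $L'$ is $\ll\theta$.

For $I\subseteq\{1,\dots,r\}$ with $d-g\le|I|\le d$, put
\[
\deg_IY=N^{d-|I|}\prod_{i\in I}M_i\cdot\overline Y .
\]
Since $M_i^2\equiv0$, we have $\deg_{L'}Y\asymp\max_I\deg_IY$. The next lemma is the reason why only $c-1$ extension heights occur in \eqref{mainineq}.

\begin{lem}\label{horizontal}
Suppose that the maximum is attained at a set $I$ with $|I|=d-g$. Let $j\notin I$ be large. Then $\deg_{I\cup\{j\}}Y\gg\deg_IY$.
\end{lem}

\begin{proof}
Put $I'=I\cup\{j\}$. After multiplying $L'$ and $\theta$ by an integer, we may assume that the $\psi_i$ lie in $X$. Push $G$ out by $(\psi_i)_{i\in I'}$, and compactify the result to a $(\mathbb P^1)^{I'}$-bundle over $A$. This bundle has dimension $d+1$. Since $\deg_IY>0$, the variety $Y$ maps generically finitely onto a dense subset of a divisor $D$ in it. By the projection formula we may replace $Y$ by $D$.

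Write $D\sim P+\sum_{i\in I'}k_iM_i^+$ with $P\in\mathrm{Pic}(A)$. Then $\deg_ID\asymp k_jN^g$ and $\deg_{I'}D\asymp PN^{g-1}$.

Put $\bar F=2\bar N+\sum_{i\in I'}\bar M_i+O(\theta)$. By Lemma \ref{nef}, the constant can be chosen so that $\bar F$, $\bar F-\bar N$ and all the $\bar F-\bar M_i$ are nef. By (B) and the maximality of $I$,
\[
\bar F^{d+1}D\ll\theta k_jN^g .
\]
Let $Z$ be an effective cycle of dimension $k$ with no component in $M_i$. By (A),
\[
\bar F^k(M_i^\pm\cdot Z)\le\bar F^k\bar M_iZ\le\bar F^{k+1}Z .
\]

Restrict $D$ to $M_j^+$ or to $M_j^-$. Then, for each $i\in I$ in turn, discard the components that are boundary divisors of the current bundle, and restrict to $M_i^+$. The height for $\bar F$ does not increase at any step. We end with two effective divisors $E^+$ and $E^-$ on $A$, with
\[
\bar N^gE^\pm\ll\theta k_jN^g .
\]
The class $M_i^+$ restricts to $-Q_{\psi_i}$ on $M_i^+$ and to $0$ on $M_i^-$. Also $M_i^-\sim M_i^++Q_{\psi_i}$. So $E^\pm\sim P+Q_{\chi^\pm}$, where the coefficient of $\psi_j$ is $-k_j$ in $\chi^+$ and $0$ in $\chi^-$. Put $\chi=\chi^+-\chi^-$ and $\bar Q=\bar Q_\chi$. Since $j$ is large, our choice of basis gives $q(\chi)\gg k_j^2\theta$.

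For $t\in\Q$, the bundle $\bar N_t=\bar N+t\bar Q+t^2q(\chi)$ is numerically a translate of $\bar N$. So it is nef, and $\bar N_t^{g+1}=0$ on $A$. We take the coefficient of $t^2$ in this identity, and use (A) and the flatness of $\bar Q$:
\[
\bar N^{g-1}\bar Q\,(E^+-E^-)=\bar N^{g-1}\bar Q^2=-\frac2g\,q(\chi)N^g .
\]
On the other hand $\bar N^{g-1}\bar N_tE^\pm\ge0$ for all $t$, so
\[
(\bar N^{g-1}\bar QE^\pm)^2\le4q(\chi)\,(PN^{g-1})(\bar N^gE^\pm).
\]
Together these give $q(\chi)N^g\ll\theta k_j\,PN^{g-1}$. Hence $k_jN^g\ll PN^{g-1}$.
\end{proof}

\begin{thm}\label{full}
Theorem \ref{main} holds when $H=G$.
\end{thm}

\begin{proof}
We claim that there is a set $I$ with $\deg_IY\gg\deg_{L'}Y$ whose complement $J$ contains at most $c-1$ large indices. Start with a set at which $\deg_IY$ is maximal. We have $|J|\le r-(d-g)=c$. So this set works, unless $|I|=d-g$ and all the elements of $J$ are large. In that case we enlarge it by Lemma \ref{horizontal}.

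Now apply Theorem \ref{weak} to $L'$:
\[
\theta^c\prod_{i\in I}\delta_i\cdot\deg_LY\ \gg\ \theta^c\deg_IY\ \gg\ \deg_{L'}G\ \gg\ \prod_{i=1}^r\delta_i\cdot\deg_LG .
\]
By \eqref{widths}, $\prod_{i\in J}\delta_i\gg\prod_{i<c}(1+q_i/\theta)^{-1/2}$. This is \eqref{mainineq} with $\theta$ in place of $\mu$. Let $\theta$ tend to $\mu_L(Y)$.
\end{proof}

The passage to translates follows \cite{CVV}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ be a translate of the subgroup $B$, and let $\theta>\mu_L(Y)$. Choose $y_0\in Y$ with $\hat h_L(y_0)\le\theta$. Then $Y-y_0$ is transverse in $B$ and has the same degree as $Y$. Since $\hat h_L(y-y_0)\le2\hat h_L(y)+2\hat h_L(y_0)$, its essential minimum is at most $4\theta$.

Let $T_B$ be the maximal torus of $B$. The map $B/T_B\to A$ is finite, and it pulls $Q_\chi$ back to $Q_{\chi|T_B}$. So the pull-back of $N$ and the image of $\Delta$ form a polarisation of $B$, with the same heights and degrees as $L$. The vector $b_{\chi|T_B}$ is an orthogonal projection of $b_\chi$. Hence the extension heights of $B$ are at most those of $G$. We apply Theorem \ref{full} to $Y-y_0\subset B$, and let $\theta$ tend to $\mu_L(Y)$.
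\end{proof}

\section{Optimality}\label{examples}

The examples come from curves with infinitely many points at which the toric part of the height vanishes, while the abelian part stays bounded.

\subsection{A curve with many points of toric height zero}
Given positive integers $t_1,\dots,t_s$, call a prime $p$ \emph{special} for a pair $\{j,k\}$, $j\neq k$, if $|t_j+t_k|_p<|2t_j|_p$.

\begin{lem}\label{integers}
There are distinct positive integers $t_1,\dots,t_s$, divisible by any prescribed power of $2$, with the following properties. The prime $2$ is never special. An odd prime $p$ is special for at most one pair $\{j,k\}$, and then $|t_j^2-1|_p$ and $|t_k^2-1|_p$ are at most $|t_j+t_k|_p$.
\end{lem}

\begin{proof}
Start with $t_1=1$. Given $t_1,\dots,t_i$, take the product of $3$ and of all odd primes dividing a non-zero number $t_j\pm t_k$ with $j,k\le i$. Let $t_{i+1}$ be a large even power of this product. The primes in the product acquire no new special pair. Every other odd prime had none and acquires at most one, whose members it does not divide. All the $t_j$ are $1$ modulo $4$, so $2$ is not special.

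Multiplying all the $t_j$ by a common factor $t$ does not change the special pairs. By the Chinese remainder theorem, choose $t$ divisible by the given power of $2$, and such that $tt_j\equiv1$ modulo the $p$-part of $t_j+t_k$ whenever $p$ is special for a pair $j<k$.
\end{proof}

Let $E$ be the curve $y^2=x(x-1)(x-2)$, and let $N=\mathcal O((0))$. The curve $E$ has potentially good reduction everywhere.

\begin{propo}\label{zero}
For every $s\ge1$ there are an extension $G_s$ of $E$ by $\Gm^s$ and a transverse curve $C_s\subset G_s\times\Gm$ with the following property. There is an infinite set of points of $C_s$ on which $\hat h_N$ is bounded and all the $\lambda_{\chi,v}$ vanish.
\end{propo}

\begin{proof}
Take $t_1,\dots,t_s$ from Lemma \ref{integers}, divisible by a large power of $2$. Let $P_k\in E$ have abscissa $t_k^2$. Let $G_s$ be the extension defined by the bundles $\mathcal O((P_k)-(-P_k))$. Their canonical rational sections give a map $\iota:E\setminus\{\pm P_k\}\to G_s$ with $\iota(0)=0$. If $\Lambda_v$ is the N\'eron function of the origin, then
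\[
\lambda_{k,v}(\iota R)=\Lambda_v(R+P_k)-\Lambda_v(R-P_k).
\]
On the double cover $x=z^2$ of $E$, consider the function
\[
u=u_1\cdots u_s,\qquad u_k=\frac{z-t_k}{z+t_k}.
\]
Let $C_s$ be the image of this cover under $(\iota,u)$. It dominates $E$. At the four points with $z=\pm t_k$, the orders of the coordinates form the vectors $\pm e_k\pm e_{s+1}$. These vectors span $\R^{s+1}$, so $C_s$ is transverse.

Take a point $(R,z)$ at which $u$ is a root of unity and $z\ne0,\infty$. The height of $z$ is bounded, hence so is $\hat h_N(R)$. We show that $\lambda_{k,v}(\iota R)=0$ for all $k$ and $v$.

\emph{Archimedean $v$.} All the $\log|u_k|$ have the sign of $-\mathrm{Re}\,z$, so $z$ is purely imaginary. Then $x<0$ and $\overline R=-R$. The point $P_k$ is real, and $\Lambda_v$ is even and invariant under conjugation. The claim follows.

\emph{Finite $v$.} Suppose that $\lambda_{k,v}(\iota R)\neq0$. We have $\Lambda_v=-\log\dist_v(\cdot,0)$, for the ultrametric distance given by a smooth model. So $\pm R$ lies in the open ball $\mathcal D$ of centre $P_k$ and radius $\dist_v(P_k,-P_k)$. This ball is an analytic open disc and contains no point of $E[2]$.

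Note that $|u_j|_v<1$ exactly on the disc $|z-t_j|_v<|2t_j|_v$, and $|u_j|_v>1$ exactly on the opposite disc. So if $\log|u_j|_v$ and $\log|u_k|_v$ have opposite signs, then the prime below $v$ is special for $\{j,k\}$.

Let $v\mid2$. There is no special pair and $|u|_v=1$, so $|z-t_k|_v=|z+t_k|_v$. Near the point $(0,0)$ of $E$ there is an odd local coordinate $z'$ with $z'^2=x$. On a small ball around $(0,0)$, the distance is proportional to the one defined by $z'$. This ball contains $\pm P_k$ and $\pm\mathcal D$, because $t_k$ is $2$-adically small. Hence $\dist_v(R,P_k)=\dist_v(R,-P_k)$, a contradiction.

Let $v\nmid2$. The functions $x$ and $x-1$ have no zeros or poles on $\mathcal D$. Therefore
\begin{equation}\label{disc}
|z^2-t_k^2|_v<\min\bigl(|t_k^2|_v,\ |t_k^2-1|_v\bigr).
\end{equation}
After replacing $z$ by $-z$ if necessary, this gives $|u_k|_v<1$. Then $|u_j|_v>1$ for some $j$, and the pair $\{j,k\}$ is special. There is no other special pair, so all the other factors are units and $|u_ju_k|_v=1$. As $t_j$ and $t_k$ are units, this says that $|z-t_k|_v=|z+t_j|_v$. Hence
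\[
|z^2-t_k^2|_v=|z-t_k|_v\ge|t_j+t_k|_v\ge|t_k^2-1|_v,
\]
which contradicts \eqref{disc}.
\end{proof}

\subsection{The proof of Theorem \ref{optimal}}
Polarise $G_s\times\Gm$ by $L=N+M_1+\dots+M_{s+1}$, where the $M_i$ now correspond to the coordinates of the torus. The isogeny $\phi=[k]\times\mathrm{id}$ has degree $k^{s+2}$, and $\phi^*L-L$ is nef. Let $C_{s,k}$ be a component of $\phi^{-1}C_s$. It is transverse, of codimension $s+1$. On the preimages of the points of Proposition \ref{zero}, the toric height is still zero and $\hat h_N$ is divided by $k^2$. So
\begin{equation}\label{family}
\mu_L(C_{s,k})\ll k^{-2},\qquad\deg_LC_{s,k}\ll k^{s+2}.
\end{equation}
If $G_s$ had rank $s'<s$, Theorem \ref{main} would give $\deg_LC_{s,k}\gg k^{2s+2-s'}$, against \eqref{family}. So $G_s$ has rank $s$.

We now take products. A product of transverse varieties is transverse. Its essential minimum is at most the sum of those of the factors, and its degree is comparable to the product of their degrees. We also have $\mu_L(G_i)=0$, because torsion points are dense. We let $G_0$ be the trivial group.

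\begin{proof}[Proof of Theorem \ref{optimal}]
(i) Let $\Phi_k\subset\Gm^2$ be the curve $x^{k^2}+y^{k^2}=1$. It has degree $\ll k^2$ and essential minimum $\ll k^{-2}$. Put $C_{0,k}=\Phi_k$, so that \eqref{family} also holds for $s=0$. Take
\[
Y_k=C_{s,k}\times\Phi_k^{\,c-s-1}\times G_{\varrho-s}.
\]
It has codimension $c$ in a group of rank $\varrho$. Its essential minimum is $\ll k^{-2}$, and its degree is $\ll k^{s+2+2(c-s-1)}=k^{2c-s}$.

(ii) Let $s'$ be the number of $i\le s$ with $\theta_i\ge\theta$. Take
\[
Y=C_{s',1}\times\Phi_1^{\,c-s'-1}\times G_{\varrho-s'} .
\]
We choose the coefficients of $L$ as follows, up to rational approximation. The elliptic curves and the factors $\Gm^2$ get the coefficient $\theta$. The $\varrho$ toric coordinates of $G_{s'}\times G_{\varrho-s'}$ get, in order, the coefficients $\sqrt{\theta\theta_i}$. If $s'\ge1$, the remaining factor $\Gm$ gets $\sqrt{\theta\theta_1}$.

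The $\varrho$ extension classes are fixed and independent, so $q_i\asymp\theta_i$. By Proposition \ref{zero}, $\mu_L(Y)\ll\theta$. If $s'\geq1$, then $\deg_LC_{s',1}\ll\sqrt{\theta\theta_1}$. In all cases,
\[
\frac{\deg_LG}{\deg_LY}\gg\theta^{c-s'}\prod_{i\le s'}\sqrt{\theta\theta_i}\asymp\theta\prod_{i=1}^{c-1}\sqrt{\theta(\theta+q_i)} .
\]
Theorem \ref{main} now forces $\mu_L(Y)\gg\theta$, and the two sides of \eqref{mainineq} are comparable.
\end{proof}

\begin{thebibliography}{CVV12}

\bibitem[AD03]{AD} F. Amoroso and S. David, \emph{Minoration de la hauteur normalis\'ee dans un tore}, J. Inst. Math. Jussieu \textbf{2} (2003), 335--381.

\bibitem[AV09]{AV} F. Amoroso and E. Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. \textbf{150} (2009), 407--442.

\bibitem[BS24]{BS} F. Balla\"y and M. Sombra, \emph{Approximation of adelic divisors and equidistribution of small points}, arXiv:2407.14978.

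\bibitem[BL04]{BL} C. Birkenhake and H. Lange, \emph{Complex abelian varieties}, second ed., Springer, 2004.

\bibitem[CL00]{CL} A. Chambert-Loir, \emph{Points de petite hauteur sur les vari\'et\'es semi-ab\'eliennes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000), 789--821.

\bibitem[CVV12]{CVV} S. Checcoli, F. Veneziano and E. Viada, \emph{A sharp Bogomolov-type bound}, New York J. Math. \textbf{18} (2012), 891--910; arXiv:1605.05198.

\bibitem[DP00]{DP00} S. David and P. Philippon, \emph{Sous-vari\'et\'es de torsion des vari\'et\'es semi-ab\'eliennes}, C. R. Acad. Sci. Paris \textbf{331} (2000), 587--592.

\bibitem[DP07]{DP07} S. David and P. Philippon, \emph{Minorations des hauteurs normalis\'ees des sous-vari\'et\'es des puissances des courbes elliptiques}, Int. Math. Res. Pap. (2007), rpm006.

\bibitem[dJ18]{dJ} R. de Jong, \emph{N\'eron--Tate heights of cycles on Jacobians}, J. Algebraic Geom. \textbf{27} (2018), 339--381.

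\bibitem[FRL06]{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006), 311--361.

\bibitem[Gal10]{Gal} A. Galateau, \emph{Une minoration du minimum essentiel sur les vari\'et\'es ab\'eliennes}, Comment. Math. Helv. \textbf{85} (2010), 775--812.

\bibitem[HLY26]{HLY} Z. Han, W. Luo and J. Yu, \emph{Uniform Mordell--Lang conjecture for semiabelian varieties}, arXiv:2609.17233.

\bibitem[Hul26]{Hul} N. Hultberg, \emph{New gap principle for semiabelian varieties using globally valued fields}, arXiv:2601.04972.

\bibitem[KV86]{KV} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986), 1--19.

\bibitem[K\"uh22]{Ku} L. K\"uhne, \emph{Points of small height on semiabelian varieties}, J. Eur. Math. Soc. \textbf{24} (2022), 2077--2131.

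\bibitem[Spi58]{Sp} F. Spitzer, \emph{Some theorems concerning 2-dimensional Brownian motion}, Trans. Amer. Math. Soc. \textbf{87} (1958), 187--197.

\bibitem[Ull98]{Ull} E. Ullmo, \emph{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. \textbf{147} (1998), 167--179.

\bibitem[Wil26]{Wil} R. Wilms, \emph{A uniform lower bound for the Zhang--Kawazumi invariant and applications to the Bogomolov conjecture}, arXiv:2609.35736.

\bibitem[Yap24]{Yap} J. W. Yap, \emph{Quantitative equidistribution of small points for canonical heights}, arXiv:2410.21679.

\bibitem[YZ17]{YZ} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017), 1123--1171.

\bibitem[Zha95]{Zh95} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995), 281--300.

\bibitem[Zha98]{Zh98} S.-W. Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. \textbf{147} (1998), 159--165.

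\end{thebibliography}
\end{document}
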